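\documentclass{amsart}
\usepackage{mathptmx, amssymb, enumerate, colonequals}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\newtheorem*{notation}{Notation}
\numberwithin{equation}{section}

\def\ge{\geqslant}
\def\le{\leqslant}
\def\phi{\varphi}
\def\to{\longrightarrow}

\def\Div{\operatorname{div}}
\def\End{\operatorname{End}}
\def\Hom{\operatorname{Hom}}
\def\IC{\operatorname{IC}}
\def\ord{\operatorname{ord}}
\def\Pic{\operatorname{Pic}}
\def\Stab{\operatorname{Stab}}
\def\Tor{\operatorname{Tor}}
\def\Tr{\operatorname{Tr}}

\def\frakm{\mathfrak{m}}
\def\frakn{\mathfrak{n}}

\def\cC{\mathcal{C}}
\def\cE{\mathcal{E}}
\def\cG{\mathcal{G}}
\def\cH{\mathcal{H}}
\def\cL{\mathcal{L}}
\def\cO{\mathcal{O}}
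\def\cP{\mathcal{P}}
\def\cQ{\mathcal{Q}}
\def\cS{\mathcal{S}}

\def\DD{\mathbb{D}}
\def\FF{\mathbb{F}}
\def\HH{\mathbb{H}}
\def\KK{\mathbb{K}}
\def\QQ{\mathbb{Q}}
\def\ZZ{\mathbb{Z}}

\begin{document}
\title{Irreducible theta divisors are normal in every characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Over the complex numbers, an irreducible theta divisor is normal with rational singularities, by a theorem of Ein and Lazarsfeld. Hacon asked whether, in positive characteristic, it is normal with $F$-rational singularities. We show that it is always normal, and that it is $F$-rational away from at most one point; such a point can exist only if the abelian variety is superspecial. The exceptional point does occur. In characteristic two it is present on every irreducible theta divisor of a superspecial abelian variety, which gives counterexamples to $F$-rationality in each dimension $g\ge 4$. In characteristic three, we obtain counterexamples from unimodular Eisenstein lattices.
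\end{abstract}
\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section*{Introduction}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

A \emph{theta divisor} on an abelian variety $A$ is an ample effective divisor $\Theta$ with
\[
h^0(A,\cO_A(\Theta))\ =\ 1;
\]
the pair $(A,\Theta)$ is then a \emph{principally polarized abelian variety}. Ein and Lazarsfeld \cite[Theorem~1]{EL} proved that an irreducible theta divisor over the complex numbers is normal and has rational singularities. In characteristic $p>0$, Hacon showed that theta divisors are $F$-pure, and asked whether the irreducible ones are normal and $F$-rational, \cite[Remark~1.3]{Hacon}. For a hypersurface, $F$-rationality is equivalent to strong $F$-regularity \cite{HH}; we say \emph{$F$-regular} for short.

We answer both parts of the question. An irreducible theta divisor is normal in every characteristic, and is $F$-regular away from at most one point, Theorem~\ref{theorem:main}. Moreover, it is $F$-regular everywhere unless $A$ is \emph{superspecial}, i.e., isomorphic as an unpolarized abelian variety to a product of supersingular elliptic curves. For given $p$ and $g\colonequals\dim A$, this leaves out only finitely many principally polarized abelian varieties. The best earlier result is due to Watson \cite{Watson} and Hacon--Patakfalvi \cite[Theorem~1.7]{HP22}, who obtain $F$-regularity when $A$ has no supersingular isogeny factor. Their hypothesis ensures that certain cohomology support loci are unions of translates of abelian subvarieties, which can fail otherwise, \cite[Proposition~1.2]{HP22}.

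The answer on $F$-rationality is negative in general. In characteristic two, an irreducible theta divisor is $F$-regular if and only if $A$ is not superspecial, and counterexamples exist precisely when $g\ge4$, Theorem~\ref{theorem:two}. In characteristic three, each indecomposable unimodular Eisenstein lattice of rank at least two yields a counterexample, Theorem~\ref{theorem:three}. Jacobians never do, Theorem~\ref{theorem:jacobian}. For $p\ge5$ we have a criterion for the exceptional point, but we do not know if it is ever met.

The strategy has a loose parallel in the work of Conca, Mostafazadehfard, Singh, and Varbaro on Hankel determinantal rings, which include tangent cones of hyperelliptic theta divisors. To prove $F$-rationality, they use an addition map, namely the parametrization of a secant variety, to pass to a regular ring; this map is not pure, but it is enough that a socle survives, \cite[Theorem~2.1]{CMSV}. We use the addition map of $A$. If $Z$ is a component of the locus where $\Theta$ is not $F$-regular, we pass to
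\[
Z^\perp\ =\ \{a\in A\mid Z+a\subseteq\Theta\},
\]
and work in the regular local ring of $A$ at a generic point of $Z^\perp$. A socle that survives there gives a nonzero cohomology class on $Z$, Proposition~\ref{proposition:socle}. This forces a decomposition $\Theta=Z+Y$, and then forces $Z$ to be a point. The passage from $Z$ to $Z^\perp$ is carried out with the Fourier--Mukai transform of Cartier modules, as developed in \cite{Hacon,HP16,HP22,Baudin}; the dimension of $Z+Y$ is computed using Weissauer's vanishing theorem~\cite{Weissauer}. For Jacobians, the rank one decomposition and the squarefree initial terms of \cite{CMSV} apply directly.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Generalities}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

The base field $k$ is algebraically closed of characteristic $p>0$. Subvarieties are closed, reduced, and irreducible, and points are closed unless they are called generic. Let $(A,\Theta)$ be a principally polarized abelian variety of dimension $g\ge2$. Set $L\colonequals\cO_A(\Theta)$, and let $\theta$ be a nonzero section of $L$. The divisor $\Theta$ is reduced, and its stabilizer in $A$ is the trivial group scheme; see \cite{Mumford} for the basic theory.

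Suppose $\Theta=D_1+D_2$ with each $D_i$ effective and nonzero. The endomorphisms $\phi_\Theta^{-1}\phi_{D_i}$ are self-adjoint and positive semidefinite, with sum $1$. Their eigenvalues are algebraic integers with all conjugates in $[0,1]$, and so equal $0$ or $1$. Hence these endomorphisms are idempotent, and $(A,\Theta)$ is a product. Except when constructing examples, \emph{we assume that $\Theta$ is irreducible}.

\begin{notation}
Let $m,p_1,p_2\colon A\times A\to A$ be the addition and the projections. We identify $A$ with its dual by means of the Poincar\'e bundle $\cP\colonequals m^*L\otimes p_1^*L^{-1}\otimes p_2^*L^{-1}$. For $a\in A$, set $P_a\colonequals\cP|_{A\times a}$; then $L\otimes P_a$ is the line bundle of the divisor $\Theta_a\colonequals\Theta-a$. For a subvariety~$X$, we write $\Stab(X)$ for the largest abelian subvariety $K$ with $X+K=X$.
\end{notation}

A prime denotes the Frobenius twist. The relative Frobenius $F\colon A\to A'$ and the Verschiebung $V\colon A'\to A$ are dual isogenies with $VF=[p]$. One has $F^*\theta'=\theta^p$, and $V^*\Theta$ is numerically equivalent to $p\Theta'$. By \cite{Oort}, the variety $A$ is superspecial if and only if the kernels of $V$ and of $F\colon A'\to A''$ coincide. Since $k$ is perfect, the projection $A'\to A$ is an isomorphism of schemes. It turns $F$ into the absolute Frobenius $F_A$, and $V$ into a finite flat endomorphism $v$ of the scheme $A$, that agrees with $[p]$ on the underlying topological space.

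For a coherent sheaf $\cG$ on $A$, set
\[
\DD(\cG)\ \colonequals\ R\cH om\big(Rp_{2*}(p_1^*\cG\otimes\cP),\ \cO_A\big).
\]
This is a perfect complex with no cohomology in positive degrees, and
\begin{equation}
\label{equation:fiber}
H^{-i}\big(\DD(\cG)\otimes^{\mathbf L}k(a)\big)\ =\ H^i(A,\cG\otimes P_a)^\vee
\quad\text{ for }\ a\in A.
\end{equation}
The contravariant functor $\DD$ is faithful by \cite{Mukai}, and $\DD(L)\cong L$. If $f\colon A_1\to A_2$ is an isogeny of principally polarized abelian varieties, with dual $f^t\colon A_2\to A_1$, then flat base change gives $\DD(f_*\cG)\cong f^{t*}\DD(\cG)$. In particular, $\DD(F_{A*}\cG)\cong v^*\DD(\cG)$.

Let $Z$ be a closed subscheme of $A$. The inclusion $I_ZL\subseteq L$ induces a surjection from $L$ to $\cH^0\DD(I_ZL)$, so there is a closed subscheme $Z^\perp$ with
\[
\cH^0\DD(I_ZL)\ =\ L|_{Z^\perp}.
\]
By~\eqref{equation:fiber}, the points of $Z^\perp$ are those $a$ for which $Z+a\subseteq\Theta$.

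Let $f\colon A_1\to A_2$ be as above, with theta bundles $L_1$ and $L_2$. As canonical bundles are trivial, $\cH om(f_*\cO_{A_1},\cO_{A_2})$ is a free $f_*\cO_{A_1}$-module, generated by a trace map $\Tr$. A nonzero section $s$ of $f^*L_2\otimes L_1^{-1}$ defines a nonzero map
\[
\kappa_s\colon f_*L_1\to L_2,\qquad u\longmapsto\Tr(su).
\]
A pair of closed subschemes $Z_i\subseteq A_i$ is \emph{$s$-compatible} if $\kappa_s$ maps $f_*(I_{Z_1}L_1)$ into $I_{Z_2}L_2$. As in Fedder's lemma \cite{Fedder}, this is equivalent to having, locally,
\[
s\,I_{Z_1}\ \subseteq\ I_{Z_2}\cO_{A_1}.
\]
The map $\DD(\kappa_s)\colon L_2\to f^{t*}L_1$ is a section of $f^{t*}L_1\otimes L_2^{-1}$, which we denote by $\widehat s$. By~\eqref{equation:fiber}, it vanishes at $a$ if and only if $\kappa_s$ induces the zero map
\begin{equation}
\label{equation:sections}
H^0(A_1,L_1\otimes P_{f^t(a)})\to H^0(A_2,L_2\otimes P_a).
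\end{equation}
The argument for (1) below is that of \cite{Hacon}.

\begin{lemma}
\label{lemma:transform}
With the notation above:
\begin{enumerate}[\ \rm(1)]
\item the section $\widehat s$ is nonzero, and the map $\kappa_s$ is surjective;
\item if $(Z_1,Z_2)$ is $s$-compatible, then $(Z_2^\perp,Z_1^\perp)$ is $\widehat s$-compatible.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Since $\DD$ is faithful, $\widehat s\neq0$. Given $x\in A_2$, choose $a$ with $\widehat s(a)\neq0$ and $x+a\notin\Theta_2$. The map~\eqref{equation:sections} is then onto, and its target is spanned by a section that does not vanish at $x$. Hence $\kappa_s$ is surjective at $x$.

(2) Apply $\cH^0\DD$ to $\kappa_s$ and to its restriction $f_*(I_{Z_1}L_1)\to I_{Z_2}L_2$. One sees that multiplication by $\widehat s$ descends to a map $L_2|_{Z_2^\perp}\to f^{t*}(L_1|_{Z_1^\perp})$.
\end{proof}

Take $f=F$ and $s=\theta^{p-1}$, and write $\kappa$ for $\kappa_s$. We say that $Z\subseteq A$ is \emph{compatible} if the pair $(Z,Z')$ is $s$-compatible, i.e., if
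\[
\theta^{p-1}I_Z\ \subseteq\ I_Z^{[p]}.
\]
Since $\kappa$ is surjective, compatible subschemes are reduced, and their irreducible components are compatible. Looking at the generic point, one sees that a compatible subvariety other than $A$ lies in $\Theta$. The map induced by $\kappa$ locally generates the module of $p^{-1}$-linear maps on~$\cO_\Theta$, and the test ideal of $\Theta$ is the smallest nonzero ideal that it preserves; see \cite{Fedder,Schwede}. Hence the closed set
\[
\Sigma\ \colonequals\ \{x\in\Theta\mid\Theta\text{ is not $F$-regular at }x\}
\]
is compatible, and contains each compatible subvariety that is properly contained in $\Theta$.

On the dual side, set
\[
\psi\ \colonequals\ \widehat{\theta^{p-1}}\ \in\ H^0(A',V^*L\otimes L'^{-1}).
\]
We say that $Y\subseteq A$ is \emph{$\psi$-compatible} if the pair $(Y',Y)$ is. By Lemma~\ref{lemma:transform}, if $Z$ is compatible then $Z^\perp$ is $\psi$-compatible. Identifying $A'$ with $A$, we may also regard $\psi$ as a map $L\to v^*L$, and $\kappa_\psi$ as a surjection $v_*L\to L$. We write $\psi_e\colon L\to v^{e*}L$ for the $e$-th iterate of $\psi$.

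\begin{lemma}
\label{lemma:components}
Let $B$ be a nonempty $\psi$-compatible subscheme of $A$, and let $\Gamma$ be the set of generic points of its components of maximal dimension. Then:
\begin{enumerate}[\ \rm(1)]
\item the map $[p]$ permutes $\Gamma$;
\item the reduced closure of a $[p]$-stable subset of $\Gamma$ is $\psi$-compatible;
\item for each $e\ge1$, the map $L|_B\to v^{e*}(L|_B)$ induced by $\psi_e$ is nonzero at each point of $\Gamma$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The surjection $v_*(L|_B)\to L|_B$ shows that $B\subseteq v(B)$ as sets. As $v$ is finite, each point of the finite set $\Gamma$ has a preimage in $\Gamma$, so $v$ permutes $\Gamma$.

(2) Fix $\xi\in\Gamma$, and set $\eta\colonequals v(\xi)$. Let $(R,\frakm)$ be the local ring $\cO_{A,\eta}$, let $S$ be the semilocal ring $(v_*\cO_A)_\eta$, and let $\frakn$ be the maximal ideal of $S$ given by $\xi$. The ideal $I\colonequals(I_B)_\eta$ is $\frakm$-primary and, by (1), the ideal $J\colonequals(v_*I_B)_\eta$ is $\frakn$-primary. After trivializing $L$, we have an $R$-linear surjection $\kappa_\psi\colon S\to R$ with $\kappa_\psi(J)\subseteq I$. It suffices to show that $\kappa_\psi(\frakn)\subseteq\frakm$.

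Let $n(\xi)$ be the least $n$ such that the $n$-th power of the maximal ideal of $\cO_{B,\xi}$ is zero. Then
\[
\frakm^{n(\xi)}\ =\ \kappa_\psi(\frakm^{n(\xi)}S)\ \subseteq\ \kappa_\psi(J)\ \subseteq\ I,
\]
so $n(\eta)\le n(\xi)$. Since $v$ permutes $\Gamma$, equality holds; call the common value $n$. If $\kappa_\psi(\frakn)=R$, then
\[
\frakm^{n-1}\ =\ \kappa_\psi(\frakm^{n-1}\frakn)\ \subseteq\ \kappa_\psi(\frakn^n)\ \subseteq\ I,
\]
contradicting the minimality of $n$.

(3) Use the same notation with $v^e$ in place of $v$. The $e$-th iterate of $\kappa_\psi$ is $\Tr(\psi_e\,\cdot\,)$, with $\Tr$ a trace map for $v^e$. If the assertion fails at $\xi$, then $t\psi_e\in IS$ for some $t\in S\smallsetminus\frakn$. The iterate then maps $tS+J=S$ into $I$, but it is surjective.
\end{proof}

The next lemma is an instance of the equivalence in \cite[Theorem~3.2.1]{Baudin}; in the case at hand there is a quick proof.

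\begin{lemma}
\label{lemma:inversion}
If $Y$ is $\psi$-compatible, then $Y^\perp$ is compatible.
\end{lemma}

\begin{proof}
By Lemma~\ref{lemma:transform}, it suffices to show that the nonzero section $\widehat\psi$ of $L^{p-1}$ is a scalar multiple of $\theta^{p-1}$. The scheme $\Theta^\perp$ is $\psi$-compatible and is supported at the origin, so the reduced point $\{0\}$ is $\psi$-compatible by Lemma~\ref{lemma:components}. The subscheme $\{0\}^\perp$ is the zero scheme of the nonzero map
\[
\cO_A\ \cong\ \DD(L\otimes k(0))\to\DD(L)\ \cong\ L,
\]
and so equals $\Theta$. Lemma~\ref{lemma:transform} now says that $\widehat\psi\,\theta$ is divisible by $\theta^p$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Normality and \texorpdfstring{$F$}{F}-regularity}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

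\begin{theorem}
\label{theorem:main}
Let $(A,\Theta)$ be a principally polarized abelian variety of dimension $g\ge2$ over an algebraically closed field of characteristic $p>0$, with $\Theta$ irreducible. Then $\Theta$ is normal, and the set $\Sigma$ of points at which it is not $F$-regular has at most one element. A point $z$ of $A$ belongs to $\Sigma$ if and only if
\begin{equation}
\label{equation:criterion}
V^*\Theta_z\ =\ p\,\Theta_z'
\quad\text{and}\quad
\Div\psi\ =\ (p-1)\,\Theta_z',
\end{equation}
where $\Theta_z'$ is the Frobenius twist of $\Theta_z$. If such a point exists, then $A$ is superspecial.
\end{theorem}

The proof plays a lower bound for $\dim Z^\perp$ against an upper bound. The following proposition gives the lower bound. It is close to the nonvanishing statement in \cite[Theorem~1.1]{HP22}, and the first step of its proof is the generic vanishing theorem \cite[Corollary~3.1.4]{HP16}, whose argument we reproduce.

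\begin{proposition}
\label{proposition:socle}
Let $Z$ be a compatible subvariety of $\Theta$, and let $c$ be the codimension of $Z^\perp$ in $A$. Then $Z^\perp$ has an irreducible component $Y$ of codimension $c$ such that
\[
H^{c-1}(Z,L\otimes P_a)\ \neq\ 0
\quad\text{ for each }\ a\in Y.
\]
\end{proposition}

\begin{proof}
Set $B\colonequals Z^\perp$. Note that $0\in B$ and $B\neq A$, so $1\le c\le g$. Set $\cG\colonequals I_ZL$ and $\cC\colonequals\DD(\cG)$. The map $\kappa\colon F_{A*}\cG\to\cG$ induces $\cC\to v^*\cC$, and hence a direct system
\[
\cC\to v^*\cC\to v^{2*}\cC\to\cdots,
\quad\text{ where }\ v^{e*}\cC\cong\DD(F_{A*}^e\cG).
\]
On $\cH^0$, the maps are those of Lemma~\ref{lemma:components}~(3).

We first show that for $j>0$, the map $\cH^{-j}(\cC)\to\cH^{-j}(v^{e*}\cC)$ is zero when $e$ is large. Choose $n$ prime to $p$ such that, with $N\colonequals L^n$, each sheaf $\cH^i(\cC)\otimes N$ is globally generated and has no higher cohomology. The sections of $\cH^{-j}(\cC)\otimes N$ then lift to $\HH^{-j}(A,\cC\otimes N)$, so it suffices to check that $\HH^{-j}(A,v^{e*}\cC\otimes N)=0$. By Serre duality and the projection formula, this group is dual to
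\[
H^j(A,\ \cG\otimes F_A^{e*}\cE),
\quad\text{ where }\ \cE\colonequals R^gp_{1*}(\cP\otimes p_2^*N^{-1}).
\]
The pullback of the vector bundle $\cE$ by $[-n]$ is a direct sum of copies of $N$, and the degree of $[-n]$ is prime to $p$. Hence the displayed group is a summand of a direct sum of copies of $H^j(A,[-n]^*\cG\otimes N^{p^e})$, which is zero for large $e$ by Serre vanishing.

Now let $\xi$ be the generic point of a component of $B$ of codimension $c$, and work over the regular local ring $R\colonequals\cO_{A,\xi}$, which has dimension $c$. Each $\cH^0(v^{e*}\cC)_\xi$ has finite length, as it is supported on $v^{-e}(B)$. By Lemma~\ref{lemma:components}~(3), the limit
\[
\Lambda\ \colonequals\ \varinjlim\ \cH^0(v^{e*}\cC)_\xi
\]
is nonzero. It therefore has a nonzero socle, and the Koszul complex identifies this socle with $\Tor_c^R(\Lambda,k(\xi))$. Since $v$ is flat, the first step shows that the other cohomology modules of the direct system have limit zero. Passing to the limit in the hyper-Tor spectral sequences gives
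\[
\varinjlim\ H^{-c}\big(v^{e*}\cC\otimes^{\mathbf L}k(\xi)\big)\ =\ \Tor_c^R(\Lambda,k(\xi))\ \neq\ 0.
\]
It follows that $H^{-c}(\cC\otimes^{\mathbf L}k(\eta))\neq0$ for some $\eta=v^e(\xi)$. By Lemma~\ref{lemma:components}~(1), the closure $Y$ of~$\eta$ is a component of $B$ of codimension $c$. Semicontinuity and~\eqref{equation:fiber} give $H^c(A,I_ZL\otimes P_a)\neq0$ for each $a\in Y$. As $H^c(A,L\otimes P_a)=0$, the assertion follows.
\end{proof}

In particular, $c\le\dim Z+1$. The next lemma will handle the case of equality.

\begin{lemma}
\label{lemma:top}
Let $Z$ be a compatible subvariety of dimension $d$, with normalization $W$. If $H^d(Z,L\otimes P_a)\neq0$, then the pullback of $P_a^{p-1}$ to $W$ is trivial.
\end{lemma}

\begin{proof}
Let $\omega_Z$ be the dualizing sheaf; it is torsion-free of rank one, and represents the functor $H^d(Z,-)^\vee$. There is a trace $T\colon F_{Z*}\omega_Z\to\omega_Z$ such that $u\longmapsto T\circ F_{Z*}u$ is a bijection from $\Hom(\cG,\omega_Z)$ to $\Hom(F_{Z*}\cG,\omega_Z)$, for each coherent sheaf $\cG$ on $Z$.

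Set $M_e\colonequals(L\otimes P_a^{p^e})|_Z$. Since $Z$ is compatible, $\kappa$ induces surjections $\kappa_e\colon F_{Z*}M_{e+1}\to M_e$. By hypothesis, there is a nonzero map $u_0\colon M_0\to\omega_Z$. Define $u_e\colon M_e\to\omega_Z$ inductively by
\[
T\circ F_{Z*}u_{e+1}\ =\ u_e\circ\kappa_e.
\]

Let $\KK$ be the function field of $Z$, and fix nonzero rational sections $\ell$, $\tau$, $\eta$ of $L|_Z$, $P_a|_Z$, $\omega_Z$ respectively. Write $T(x\eta)=t(x)\eta$ for $x\in\KK$. As $t$ generates the $p^{-1}$-linear maps on $\KK$, there is a nonzero $\gamma\in\KK$ with $\kappa(x\ell)=t(\gamma x)\ell$. Writing $u_e(\ell\tau^{p^e})=h_e\eta$, the recursion reads $h_{e+1}=\gamma h_e^p$, so
\[
h_e\ =\ \gamma^{(p^e-1)/(p-1)}\,h_0^{p^e}.
\]
Let $D$ be a prime divisor on $W$. Since $\omega_Z$ is coherent and $u_e$ is regular, the integers
\[
\ord_D(h_e)-\ord_D(\ell)-p^e\ord_D(\tau)
\]
are bounded below independently of $e$. Dividing by $p^e$ and taking the limit, we get
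\[
\ord_D\big(\gamma\,h_0^{p-1}\tau^{1-p}\big)\ \ge\ 0.
\]
Thus the pullback of $P_a^{1-p}$ to $W$ has a nonzero section. Being numerically trivial, it is trivial.
\end{proof}

The upper bound for $\dim Z^\perp$ comes from a statement about sums of subvarieties. In characteristic zero this is proved with tangent spaces, see \cite{Debarre}. In positive characteristic, Debarre and Moonen \cite{DM} treat simple abelian varieties by means of perverse sheaves. We follow their method, which rests on \cite[Theorems~2 and~3]{Weissauer}:

\begin{theorem}[Weissauer]
\label{theorem:weissauer}
Let $X$ be an abelian variety over $\overline\FF_p$, and let $\cS$ be a perverse $\overline\QQ_\ell$-sheaf on $X$ that is defined over a finite field, where $\ell\neq p$.
\begin{enumerate}[\ \rm(1)]
\item There is a rank one local system $\cL$ on $X$ with $H^i(X,\cS\otimes\cL)=0$ for all $i\neq0$.
\item If $\cS$ is simple and has Euler characteristic zero, then it is invariant under translation by a nonzero abelian subvariety.
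\end{enumerate}
\end{theorem}

\begin{lemma}
\label{lemma:sum}
Let $Z$ and $Y$ be subvarieties of an abelian variety $X$ over $k$. If $\Stab(Z+Y)=0$, then $\dim(Z+Y)=\dim Z+\dim Y$.
\end{lemma}

\begin{proof}
After spreading out and specializing, we may assume that $k=\overline\FF_p$. Set $n\colonequals\dim Z+\dim Y$, and suppose that $r\colonequals n-\dim(Z+Y)$ is positive. By the decomposition theorem \cite{BBD}, the complex
\[
\cQ\ \colonequals\ Rm_*(\IC_Z\boxtimes\IC_Y)
\]
is a direct sum of shifts of simple perverse sheaves, each defined over a finite field. A general fiber $\Phi$ of $Z\times Y\to Z+Y$ has pure dimension $r$, and the smooth locus of $Z\times Y$ is dense in~it. By the support condition for intersection complexes, the stalk of $\cQ$ at a general point of $Z+Y$, in degree $2r-n$, is $H^{2r}(\Phi,\overline\QQ_\ell)\neq0$. Since $2r-n=r-\dim(Z+Y)$, it follows that $\cQ$ has a summand $\cS[-r]$, with $\cS$ a simple perverse sheaf whose support is $Z+Y$.

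Choose $\cL$ as in Theorem~\ref{theorem:weissauer} for the perverse sheaf $\IC_Z\oplus\IC_Y\oplus\,\cS$. As $m^*\cL=\cL\boxtimes\cL$, the K\"unneth formula shows that $\cQ\otimes\cL$ has cohomology only in degree zero. Since $r\neq0$, we get $H^0(X,\cS\otimes\cL)=0$, so $\cS\otimes\cL$ has Euler characteristic zero. Twisting by $\cL$ does not change the Euler characteristic. Hence $\cS$, and with it $Z+Y$, is invariant under a nonzero abelian subvariety, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:main}]
Let $Z$ be an irreducible component of $\Sigma$; it is compatible, and $\dim Z\le g-2$. Take $Y$ and $c$ as in Proposition~\ref{proposition:socle}. Then $c\le\dim Z+1\le g-1$, so $Y$ has positive dimension. Note that $Z+Y\subseteq\Theta$. Set
\[
K\ \colonequals\ \Stab(Z+Y).
\]

We claim that $K$ stabilizes both $Y$ and $Z$. The irreducible set $Y+K$ lies in $Z^\perp$ and contains the component $Y$, so it equals $Y$. Let $Y_1$ be the reduced union of the subvarieties $[p^j]Y$ for $j\ge0$. By Lemma~\ref{lemma:components}, this is a finite union of components of $Z^\perp$, and is $\psi$-compatible. It is $K$-invariant since $[p]K=K$. Consequently $Y_1^\perp$ contains $Z+K$, and it is compatible by Lemma~\ref{lemma:inversion}. Let $Z_1$ be a component of $Y_1^\perp$ containing $Z+K$. As $Z_1+Y\subseteq\Theta$ with $\dim Y>0$, the compatible subvariety $Z_1$ is neither $A$ nor $\Theta$. Therefore $Z_1\subseteq\Sigma$, which gives $Z=Z_1=Z+K$, as claimed.

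Let $\overline Z$ and $\overline Y$ be the images of $Z$ and $Y$ in $A/K$. The map $Z\to\overline Z$ is flat, and its fibers are translates of $K$, on which the ample line bundle $L\otimes P_a$ has no higher cohomology. Hence $H^i(Z,L\otimes P_a)=0$ for $i>\dim\overline Z$, and Proposition~\ref{proposition:socle} yields
\[
\dim\overline Z\ \ge\ c-1.
\]
Since $\Stab(\overline Z+\overline Y)=0$, Lemma~\ref{lemma:sum} gives
\[
\dim(Z+Y)\ =\ \dim\overline Z+\dim\overline Y+\dim K\ =\ \dim\overline Z+(g-c)\ \ge\ g-1.
\]
It follows that $Z+Y=\Theta$, and hence that $K=0$ and $\dim Z=c-1$.

We can now apply Lemma~\ref{lemma:top}: for each $a\in Y$, the bundle $P_a^{p-1}$ is trivial on the normalization $W$ of $Z$. Let $H$ be the abelian subvariety generated by $Z-Z$, and let $H^\circ$ be the reduced identity component of the kernel of $A\to\Pic^0(H)$. Then $\dim H+\dim H^\circ=g$. The Albanese variety of $W$ surjects onto $H$, so $\Pic^0(H)\to\Pic^0(W)$ has finite kernel. Thus $Y$ lies in a translate of $H^\circ$, while $Z$ lies in a translate of $H$. Since
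\[
\dim Z+\dim Y\ =\ g-1,
\]
one of these two inclusions is an equality. If $Y$ were a translate of $H^\circ$, then $\Theta=Z+Y$ would have a stabilizer of positive dimension. So $Z$ is a translate of $H$; then $H$ stabilizes $\Theta$, and hence $H=0$. We have proved that $Z$ is a point, say $z$.

The support of $Z^\perp$ is $\Theta_z$. By Lemma~\ref{lemma:components}, the divisor $\Theta_z$ is $\psi$-compatible, and $V(\Theta_z')=\Theta_z$. Compatibility says that $\Div\psi+\Theta_z'-V^*\Theta_z$ is effective; as it is numerically trivial, we have
\begin{equation}
\label{equation:psi}
\Div\psi\ =\ V^*\Theta_z-\Theta_z'.
\end{equation}
The components of $V^*\Theta_z$ are the translates of $\Theta_z'$ by the $k$-points of $\ker V$. These translates are distinct, and occur with a common multiplicity $\mu$. Since $V^*\Theta_z$ is numerically equivalent to $p\Theta'$, either $\mu=1$ and there are $p$ components, or else $\mu=p$ and there is one.

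In the first case, the identity component $G$ of $\ker V$ is an infinitesimal group scheme of order $p^{g-1}>1$ that stabilizes the reduced divisor $V^*\Theta_z$. The pullbacks of $\Theta_z'$ under the action and the projection $G\times A'\to A'$ are then Cartier divisors that agree at their generic points. As $G\times A'$ is Cohen--Macaulay, they are equal. Thus $G$ stabilizes $\Theta_z'$, which is impossible.

Hence $V^*\Theta_z=p\Theta_z'$, and together with~\eqref{equation:psi} this gives~\eqref{equation:criterion}. The second equation in~\eqref{equation:criterion} determines $z$, so $\Sigma=\{z\}$. The first shows that $\ker V$ stabilizes $p\Theta_z'=F^*\Theta_z''$. By faithful flatness, the image of $\ker V$ under $F\colon A'\to A''$ stabilizes $\Theta_z''$, and is therefore trivial. So $\ker V\subseteq\ker F$. Both have order $p^g$, so they are equal, and $A$ is superspecial.

Conversely, suppose that $z$ satisfies~\eqref{equation:criterion}. Then $\Theta_z$ is $\psi$-compatible, so $\Theta_z^\perp$ is compatible by Lemma~\ref{lemma:inversion}. Its support is $\{z\}$, and hence $z\in\Sigma$.

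It remains to prove normality. The hypersurface $\Theta$ is Cohen--Macaulay, and is normal outside $\Sigma$. If $g\ge3$, Serre's criterion applies. If $g=2$, then $\Theta$ is a curve of arithmetic genus two, and its normalization has genus at least two since $\Theta-\Theta$ generates $A$; thus $\Theta$ is smooth.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Characteristics two and three}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

When $p=2$, the divisor of $\psi$ is itself a theta divisor, and the criterion~\eqref{equation:criterion} can be decided completely:

\begin{theorem}
\label{theorem:two}
Let $(A,\Theta)$ be a principally polarized abelian variety of dimension $g\ge2$ in characteristic two, with $\Theta$ irreducible. Then $\Theta$ is $F$-rational if and only if $A$ is not superspecial. Superspecial examples with $\Theta$ irreducible exist precisely when $g\ge4$.
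\end{theorem}

The last assertion is deduced from the mass formula of Ekedahl and Hashimoto--Ibukiyama, see \cite[Theorem~3.1]{Yu}:

\begin{theorem}[Mass formula]
\label{theorem:mass}
Let $M_g$ be the sum of the reciprocals of the orders of the automorphism groups of the principally polarized superspecial abelian varieties of dimension $g$ over $k$, taken up to isomorphism. Then
\[
M_g\ =\ r_1r_2\cdots r_g,
\quad\text{ where }\ r_i\colonequals\tfrac12\,|\zeta(1-2i)|\,\big(p^i+(-1)^i\big).
\]
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{theorem:two}]
If $A$ is not superspecial, then $\Theta$ is $F$-rational by Theorem~\ref{theorem:main}. Assume that $A$ is superspecial. The divisor of $\psi$ is numerically equivalent to $\Theta'$, and so equals $\Theta_z'$ for some $z$. The linear equivalence class of $V^*\Theta_a-\Theta_a'$ does not depend on $a$, since $V^*P_a$ and the twist of $P_a$ both equal $P_{F(a)}$. Hence $V^*\Theta_z$ is linearly equivalent to $2\Theta_z'$. As $V$ and $F\colon A'\to A''$ have the same kernel, $V^*\Theta_z$ is the pullback of a divisor under $F$, and so has the form $2D$ with $D$ effective. The group $\Pic(A')$ has no elements of order two, because the $2$-rank is zero. Thus $D$ is linearly equivalent to $\Theta_z'$, and therefore equal to it. So $z$ satisfies~\eqref{equation:criterion}, and $\Theta$ is not $F$-rational at $z$.

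For the existence statement, recall that $\Theta$ is reducible precisely when $(A,\Theta)$ is a product, and that factors of a superspecial variety are superspecial. For $p=2$, one has
\[
r_1=\frac1{24},\quad r_2=\frac1{48},\quad r_3=\frac1{72},\quad r_4=\frac{17}{480},\quad r_5=\frac{31}{264}.
\]
Let $E$ be the supersingular elliptic curve; it has $24$ automorphisms. With the product polarization, $E^g$ contributes $1/(24^gg!)$ to $M_g$. This is all of $M_g$ for $g\le3$, so there are no other examples in these dimensions. Consequently $E^4$ is the only product in dimension four, and it does not exhaust $M_4$ since $r_4>1/96$.

Let $g\ge5$. For $i\ge3$, the functional equation of $\zeta$ gives
\[
\frac{r_{i+1}}{r_i}\ =\ \frac{2i(2i+1)}{4\pi^2}\cdot\frac{\zeta(2i+2)}{\zeta(2i)}\cdot\frac{2^{i+1}+(-1)^{i+1}}{2^i+(-1)^i}\ \ge\ \frac{42}{4\pi^2\zeta(6)}\cdot\frac{31}{17}\ >\ \frac32.
\]
Since $r_5>5/48$, it follows that $r_g>g/48$. Since $r_2<r_4$, it also follows that $r_i\le r_{g+1-i}$ for $2\le i\le g/2$. The proportion of $M_g$ that comes from products is therefore at most
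\[
\sum_{1\le j\le g/2}\frac{M_jM_{g-j}}{M_g}\ =\ \sum_{1\le j\le g/2}\ \prod_{i=1}^j\frac{r_i}{r_{g+1-i}}\ \le\ \frac g2\cdot\frac{r_1}{r_g}\ <\ 1.\qedhere
\]
\end{proof}

Now let $p=3$. The supersingular elliptic curve $E$ has an automorphism $\omega$ of order three, so $\End(E)$ contains the Eisenstein integers $\ZZ[\omega]$. The Gram matrix of a positive definite unimodular Hermitian $\ZZ[\omega]$-lattice of rank $g$, composed with the product polarization, is a principal polarization on $E^g$ that is invariant under the diagonal action of $\omega$.

\begin{theorem}
\label{theorem:three}
Let $p=3$, and let $(A,\Theta)$ arise as above from an indecomposable lattice of rank $g\ge2$. Then $\Theta$ is irreducible, and is not $F$-rational.
\end{theorem}

The smallest such lattice is the Coxeter--Todd lattice, of rank six; many others are listed in \cite{Feit,AS}.

\begin{proof}
The polarization is represented by $4^g$ symmetric line bundles, and these are permuted by $\omega$. After a translation, we may thus assume that $\Theta$ is invariant under $-1$ and $\omega$.

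The components of $\Theta$ give orthogonal self-adjoint idempotents of $\End(A)$, which are permuted under conjugation by $\omega$. If one of these, say $\epsilon$, is not fixed, then
\[
0\ =\ \epsilon(1+\omega+\omega^2)\epsilon\ =\ \epsilon,
\]
which is absurd. So the idempotents commute with $\omega$. The centralizer of $\omega$ in $\End(E)$ is $\ZZ[\omega]$, so they are matrices over $\ZZ[\omega]$, and they decompose the lattice orthogonally. Hence $\Theta$ is irreducible.

For a homomorphism $x$ from an abelian variety $X$ to $A$, let $Q(x)$ be the class of $x^*L$ in $\Pic(X)$, written additively. By the theorem of the cube, $\beta(x,y)\colonequals Q(x+y)-Q(x)-Q(y)$ is biadditive. Both $Q$ and $\beta$ are invariant under $-1$ and $\omega$. Set $\rho\colonequals\omega-\omega^2$, so that $\rho^2=-3$. Using $1+\omega+\omega^2=0$, one gets $\beta(x,\omega x)=-Q(x)$, and
\[
Q(\rho x)\ =\ 3Q(x),\qquad\beta(x,\rho y)\ =\ -\beta(\rho x,y).
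\]
On $E$, the isogeny $\rho$ is inseparable of degree three. Hence $\rho=\iota F$ for an isomorphism $\iota\colon A'\to A$, and $F^*\iota^*L\cong L^3\cong F^*L'$. As the $3$-rank is zero, $F^*$ is injective on Picard groups, so $\iota^*\Theta=\Theta'$. Identify $(A',\Theta')$ with $(A,\Theta)$ using $\iota$. Then $F=\rho$ and $V=-\rho$, so
\[
V^*\Theta\ =\ 3\Theta.
\]
By Theorem~\ref{theorem:main} with $z=0$, it remains to show that $\Div\psi=2\Theta$.

Let $x,u_1,u_2$ be the projections $A^3\to A$, and set
\[
b_1\colonequals\omega u_2-\omega^2u_1
\quad\text{and}\quad
b_2\colonequals\omega u_1-\omega^2u_2.
\]
Then $b_1+b_2=\rho(u_1+u_2)$, and $Q(b_1)+Q(b_2)=Q(u_1+u_2)+Q(u_1)+Q(u_2)$. Therefore
\[
Q(x)+Q(x+b_1)+Q(x+b_2)\ =\ Q(\rho x-u_1-u_2)+Q(u_1)+Q(u_2).
\]
The right side is the pullback, under $(x,u_1,u_2)\longmapsto(y,u_1,u_2)$ with $y=\rho x$, of a principal polarization on $A^3$. The sections of the latter are the multiples of $\theta(y-u_1-u_2)\theta(u_1)\theta(u_2)$. Taking the trace in the variable $x$, we conclude that there is a scalar $\lambda$ with
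\[
\Tr\big(\theta(x)\,\theta(x+b_1)\,\theta(x+b_2)\big)\ =\ \lambda\,\theta(y-u_1-u_2)\,\theta(u_1)\,\theta(u_2).
\]
Fix $a\in A$, and specialize to $u_1=\omega a$ and $u_2=\omega^2a$. Then $b_1=0$ and $b_2=Va$, so
\[
\Tr\big(\theta(x)^2\,\theta(x+Va)\big)\ =\ \lambda\,\theta(y+a)\,\theta(\omega a)\,\theta(\omega^2a).
\]
The left side spans the image of the map~\eqref{equation:sections} for $s=\theta^2$. Since $\psi\neq0$, we see that $\lambda\neq0$, and that $\psi(a)=0$ if and only if $a\in\Theta$. As $\Div\psi$ is numerically equivalent to $2\Theta$, it equals~$2\Theta$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Jacobians}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Superspecial Jacobians of dimension at least two exist in odd characteristic, see \cite{Ekedahl}. The next result therefore shows that the first assertion of Theorem~\ref{theorem:two} is special to $p=2$.

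\begin{theorem}
\label{theorem:jacobian}
The theta divisor of the Jacobian of a smooth projective curve $C$ of genus $g\ge2$ is $F$-regular, in every positive characteristic.
\end{theorem}

As in \cite[Theorems~2.1 and~4.1]{CMSV}, we write a matrix of linear forms as a sum of rank one matrices, and exhibit a squarefree initial term. When $C$ is hyperelliptic of genus $2t-1$, and $M$ below is the $(t-1)$-st power of the hyperelliptic bundle, the matrix in question is the $t\times t$ Hankel matrix.

\begin{proof}
The divisor $\Theta$ is irreducible, so by Theorem~\ref{theorem:main} it suffices to show that no point $z\in\Theta$ is compatible. Let $M$ be the line bundle of degree $g-1$ corresponding to $z$, and set $t\colonequals h^0(M)$. Then $1\le t<g$ by Clifford's theorem. Choose bases $\alpha_1,\dots,\alpha_t$ of $H^0(M)$ and $\beta_1,\dots,\beta_t$ of $H^0(\omega_C\otimes M^{-1})$. Let $\frakm$ be the maximal ideal of $\cO_{A,z}$. By \cite{Kempf}, a local equation $\theta$ for $\Theta$ is the determinant of a $t\times t$ matrix over $\frakm$, whose linear part is the matrix $(\alpha_i\beta_j)$ over $\frakm/\frakm^2=H^0(\omega_C)$.

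Take general points $q_1,\dots,q_g$ of $C$, and trivialize the fibers of $M$ and $\omega_C$ at these. Let $x_1,\dots,x_g$ be the basis of $H^0(\omega_C)$ dual to the evaluations at the points $q_l$. Then
\[
(\alpha_i\beta_j)\ =\ \sum_{l=1}^g x_l\,\big(\alpha_i(q_l)\,\beta_j(q_l)\big)
\]
is a sum of rank one matrices. By the Cauchy--Binet formula, its determinant $f$ is a linear combination of squarefree monomials. The coefficient of $x_1\cdots x_t$ is
\[
\det\big(\alpha_i(q_l)\big)_{i,l\le t}\ \cdot\ \det\big(\beta_j(q_l)\big)_{j,l\le t},
\]
which is nonzero as the points are general. Thus $f$ is the lowest degree part of $\theta$, and its lexicographic initial monomial is $x_1\cdots x_t$. Lift the $x_l$ to generators of $\frakm$. The monomial $x_g(x_1\cdots x_t)^{p-1}$ then occurs in the expansion of $x_g\theta^{p-1}$, so $\theta^{p-1}\frakm\nsubseteq\frakm^{[p]}$.
\end{proof}

\begin{remark}
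Theorems~\ref{theorem:two} and~\ref{theorem:jacobian} together imply that, in characteristic two, no curve of genus at least two has a superspecial Jacobian. This agrees with the bound of Ekedahl \cite{Ekedahl} on the genus of a superspecial curve.
\end{remark}

The arguments that produce exceptional points for $p=2$ and $p=3$ do not appear to extend to larger primes. By Theorem~\ref{theorem:main}, what is left is a question about the identities~\eqref{equation:criterion} on finitely many abelian varieties for each $p$ and $g$:

\begin{question}
If $p\ge5$, are the irreducible theta divisors on superspecial abelian varieties $F$-regular?
\end{question}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\end{document}
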